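\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\square$\medskip}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bms}{\mathsf{m}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\oN}{\overline{N}}
\newcommand{\oP}{\overline{P}}
\newcommand{\oB}{\overline{B}}
\newcommand{\onu}{\overline{\nu}}
\newcommand{\osigma}{\overline{\sigma}}

\begin{document}

\title{Entropy and its maximizing measures for noncompact homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be any Zariski dense discrete subgroup of a semisimple
group $G$. We prove that the topological entropy of the translation of
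$\Gamma\backslash G$ by $g$ is the value of Quint's growth indicator
at the Jordan projection of $g$, whenever this projection is interior
to the limit cone. Such a translation has a measure of maximal entropy
if and only if there is a finite Bowen--Margulis--Sullivan measure.
This extends the theorem of Otal and Peign\'e to every rank. As an
application, when $G$ has no factor of rank one, the existence of a
measure of maximal entropy characterizes lattices. For all the other
subgroups, measures of almost maximal entropy escape to infinity.
\end{abstract}

\section{Introduction}

Bowen computed in \cite{bowen} the entropy of two classes of algebraic
maps: endomorphisms of Lie groups and affine maps of compact
homogeneous spaces. For a translation $T_g(x)=xg$ of a compact
quotient $X=\Gamma\backslash G$ of a semisimple group, his formula
reads
\[
h(T_g)=\sum_{|\chi|>1}\log|\chi|=2\rho(\lambda(g)),
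\]
where $\chi$ ranges over the eigenvalues of $\mathrm{Ad}(g)$, $2\rho$
is the sum of the positive roots with multiplicities and $\lambda(g)$
is the Jordan projection of $g$.

Following Handel and Kitchens \cite{hk}, Patr\~ao defined in
\cite{patrao} an intrinsic entropy $h(T)$ for proper maps of locally
compact spaces and proved that
\[
\sup_\mu h_\mu(T)=h(T)=\min_d h_d(T).
\]
He observed that, without compactness, Bowen's formulas may
overestimate $h(T)$, and he asked for the true value in the case of
automorphisms of Lie groups. That case was settled in
\cite{cp,patrao2}: all of the entropy comes from a torus. Here we
consider the same question for homogeneous spaces.

For translations of spaces of infinite volume, the answer is known
when $G$ has rank one. Extending work of Sullivan \cite{sullivan},
Otal and Peign\'e showed in \cite{op} that the entropy of the geodesic
flow is the critical exponent of $\Gamma$. They also showed that a
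measure of maximal entropy exists exactly when the
Bowen--Margulis--Sullivan (BMS) measure is finite, and that it is then
unique. In higher rank, the critical exponent is replaced by the
growth indicator $\psi_\Gamma$ of Quint \cite{quint1}, a concave
function on the limit cone $\cL$ of Benoist \cite{benoist1}. The
ergodicity of translation flows with respect to BMS measures was
studied in \cite{bllo}, and the groups with a finite BMS measure were
classified by Fr\k{a}czyk and Lee \cite{fl}. Analogues of the
Otal--Peign\'e theorem are due to Sambarino \cite{sambarino} for
Anosov groups and to Kim and Oh \cite{ko} for relatively Anosov
groups. These concern an auxiliary flow, in which all but one of the
directions of the Cartan subspace have been divided out, and not the
translations of $X$.

We prove the theorem for the translations themselves, assuming only
that $\Gamma$ is discrete and Zariski dense. Our first main result,
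Theorem \ref{thmvp}, is the formula
\[
h(T_g)=\sup_\mu h_\mu(T_g)=\psi_\Gamma(\lambda(g)),
\qquad \lambda(g)\in\inte\cL .
\]
This value is approached on compact invariant sets. If $\lambda(g)$
lies outside $\cL$, the entropy is zero. On the boundary of $\cL$,
which contains all the singular directions of $\cL$, we obtain only
the inequality $h(T_g)\le\psi_\Gamma(\lambda(g))$, and we show by an
example that it can be strict. The upper bound is proved in the second
section and the lower bound in the third.

Our second main result, Theorem \ref{thmmme}, occupies the fourth
section. It states that the above supremum is attained if and only if
$X$ carries a finite BMS measure. The maximizing measure is then
unique modulo a compact group. When the supremum is not attained,
every sequence of measures approaching it loses all of its mass. The
essential point is that a measure which maximizes the entropy of one
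single translation becomes invariant, modulo the same compact group,
under a whole maximal split torus.

The last section combines these results with \cite{fl}. If $G$ has no
factor of rank one and $\lambda(g)\in\inte\cL$, then
\[
T_g \mbox{ has a measure of maximal entropy}
\iff \Gamma \mbox{ is a lattice}.
\]
This contrasts with rank one, where every convex cocompact group has
such a measure. We also determine when Bowen's formula holds in a
simple group of higher rank, and we characterize the temperedness of
$L^2(X)$ by entropy.

\section{Topological entropy and the growth indicator}

Throughout, $G\subset\mathrm{SL}(V)$ is the identity component of a
semisimple real algebraic group, without compact factors, and $\Gamma$
is a Zariski dense discrete subgroup. We fix a Cartan decomposition
$G=K\exp(\fa^+)K$, where $\fa^+$ is a closed Weyl chamber of the
Cartan subspace $\fa$, with its Euclidean norm. Let $A=\exp\fa$ and
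let $M$ be the centralizer of $A$ in $K$. Let $N$ and $\oN$ be the
unipotent groups of the positive and of the negative roots, and put
$P=MAN$ and $\oP=MA\oN$. Interiors and boundaries of cones are taken
in $\fa$.

We fix a left invariant and right $K$-invariant Riemannian distance
$d$ on $G$. We also write $d$ for the induced distance on
$X=\Gamma\backslash G$, and $\pi:G\to X$ for the projection. The map
$T_g$ extends to a homeomorphism of the one point compactification
$\widetilde X$. By \cite{patrao}, $h(T_g)$ is the entropy of this
extension and
\begin{equation}\label{eqpatrao}
h(T_g)=\sup_\mu h_\mu(T_g),
\end{equation}
where $\mu$ ranges over the invariant probabilities on $X$ and an
empty supremum is zero.

The \emph{Cartan projection} $\kappa:G\to\fa^+$ is defined by
$g\in Ke^{\kappa(g)}K$. It satisfies
\begin{equation}\label{eqkappa}
\|\kappa(xgy)-\kappa(g)\|\le\|\kappa(x)\|+\|\kappa(y)\|.
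\end{equation}
The \emph{Jordan projection} is $\lambda(g)=\lim\kappa(g^n)/n$. If
$\lambda(g)\in\inte\fa^+$, then $g$ is called \emph{loxodromic} and is
conjugate to $me^{\lambda(g)}$ for some $m\in M$. Conjugate elements
give topologically conjugate translations.

The \emph{limit cone} $\cL\subset\fa^+$ is the asymptotic cone of
$\kappa(\Gamma)$. For $v\in\fa$, we put
\[
\Gamma(v,n,\varepsilon)=
\{\gamma\in\Gamma:\|\kappa(\gamma)-nv\|\le\varepsilon n\}.
\]
The \emph{growth indicator} is
\[
\psi_\Gamma(v)=\lim_{\varepsilon\downarrow0}\limsup_{n\to\infty}
\frac1n\log\#\Gamma(v,n,\varepsilon).
\]
Cutting a narrow cone around $v$ into slices of bounded thickness, one
sees that this agrees with the usual definition by Poincar\'e series
over cones. We use the following theorems.
\begin{itemize}
\item[(B1)] The cone $\cL$ is convex with nonempty interior, and the
rays through $\lambda(\Gamma)$ are dense in it \cite{benoist1}.
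\item[(B2)] The Jordan projections of the loxodromic elements of
$\Gamma$ generate a dense subgroup of $\fa$ \cite{benoist2}.
\item[(Q1)] The function $\psi_\Gamma$ is positively homogeneous and
concave. It is finite and nonnegative on $\cL$, positive on
$\inte\cL$ and equal to $-\infty$ outside $\cL$ \cite{quint1}.
\end{itemize}

The first lemma says that an orbit segment with ends in a compact set
is determined, up to polynomially many choices, by the element of
$\Gamma$ which it follows. No control is needed on the injectivity
radius along the segment.

\begin{lemma}\label{lempoly}
Let $g\in G$, let $C\subset G$ be compact and let $\varepsilon>0$.
There is $b>0$ such that, for all $n\ge1$ and $\gamma\in\Gamma$, the
set $C\cap\gamma Cg^{-n}$ is a union of at most $(1+n)^b$ sets on each
of which $d(xg^i,x'g^i)<\varepsilon$ for $0\le i\le n$.
\end{lemma}
\begin{proof}
Let $\theta(y)=g^{-1}yg$ act on $\mathrm{End}(V)$, endowed with an
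operator norm, and consider the norm
$|y|_n=\max_{0\le i\le n}|\theta^iy|$. Split $\mathrm{End}(V)$
according to whether the eigenvalues of $\theta$ have modulus at most
one or greater than one. The positive powers of $\theta$ grow at most
polynomially on the first summand, and the negative powers are bounded
on the second. Hence, for some constants $c$ and $k$,
\[
|y|_n\le c(1+n)^k(|y|+|\theta^ny|).
\]
Fix $x_0\in C\cap\gamma Cg^{-n}$. For any $x$ in this set, the element
$y=x_0^{-1}x$ and its image $\theta^ny$ belong to the symmetric
compact set $C^{-1}C$. Thus $|y|_n$ and $|y^{-1}|_n$ are bounded by a
polynomial $p(n)$ which does not depend on $\gamma$.

In a normed space of dimension $l$, a ball of radius $p(n)$ is covered
by at most $(1+4p(n)/\delta)^l$ sets of diameter at most $\delta$. If
$y=x_0^{-1}x$ and $y'=x_0^{-1}x'$ lie in one such set, then
\[
|(xg^i)^{-1}x'g^i-1|=|\theta^i(y^{-1})\,\theta^i(y'-y)|\le p(n)\delta
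\qquad(0\le i\le n).
\]
It suffices to take $\delta$ equal to a small constant divided by
$p(n)$.
\end{proof}

We can therefore bound entropy by counting elements of $\Gamma$.

\begin{lemma}\label{lemcount}
Let $\mu$ be an ergodic $T_g$-invariant probability, let $C\subset G$
be compact, and let $c>0$ and $s\in\mathbb R$. Suppose that, for
infinitely many $n$, there is $\Gamma_n\subset\Gamma$ with
\[
\#\Gamma_n\le e^{ns}\qquad\mbox{and}\qquad
\mu\left(\pi(C\cap\Gamma_nCg^{-n})\right)\ge c.
\]
Then $h_\mu(T_g)\le s$.
\end{lemma}
\begin{proof}
We may assume that $c<1$. Fix a metric on $\widetilde X$ and let
$G_n(\varepsilon,c)$ be the least number of $(n,\varepsilon)$-Bowen
balls of this metric whose union has measure at least $c$. Katok's
formula \cite[Theorem 1.1]{katok} gives
\[
h_\mu(T_g)=\lim_{\varepsilon\downarrow0}\liminf_{n\to\infty}
\frac1n\log G_n(\varepsilon,c).
\]
The inclusion of $(X,d)$ in $\widetilde X$ is uniformly continuous. By
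Lemma \ref{lempoly}, for each $\varepsilon$ there is $b$ such that
$G_n(\varepsilon,c)\le(1+n)^be^{ns}$ for infinitely many $n$.
\end{proof}

\begin{proposition}\label{propupper}
For every $g\in G$ and every $T_g$-invariant probability $\mu$, we
have $h_\mu(T_g)\le\psi_\Gamma(\lambda(g))$. In particular, there is
no such probability if $\lambda(g)\notin\cL$.
\end{proposition}
\begin{proof}
By ergodic decomposition, we may assume that $\mu$ is ergodic. Let
$s>\psi_\Gamma(\lambda(g))$ and let $C\subset G$ be compact. By
(\ref{eqkappa}), for each $\varepsilon>0$ the set
$\Gamma_n=\Gamma\cap Cg^nC^{-1}$ is eventually contained in
$\Gamma(\lambda(g),n,\varepsilon)$. Hence
\begin{equation}\label{eqtube}
\#(\Gamma\cap Cg^nC^{-1})\le e^{ns}\qquad\mbox{for all large }n.
\end{equation}
Choose $C$ so that $\Omega=\pi(C)$ has positive measure. By the
ergodic theorem, the set
$\Omega\cap T_g^{-n}\Omega=\pi(C\cap\Gamma_nCg^{-n})$ has measure at
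least $\mu(\Omega)^2/2$ for infinitely many $n$. Lemma \ref{lemcount}
gives $h_\mu(T_g)\le s$.
\end{proof}

The same counting controls the entropy carried by mass which escapes
to infinity. Inequalities of this type appear in rank one in
\cite{ekp,rv}. Vague convergence means convergence against compactly
supported continuous functions.

\begin{proposition}\label{propescape}
Let $\mu_k$ be $T_g$-invariant probabilities converging vaguely to
$c\mu$, where $0<c\le1$ and $\mu$ is a probability. Then
\[
\limsup_{k\to\infty}h_{\mu_k}(T_g)\le
c\,h_\mu(T_g)+(1-c)\,\psi_\Gamma(\lambda(g)).
\]
\end{proposition}
\begin{proof}
Write $T=T_g$ and fix $s>\psi_\Gamma(\lambda(g))\ge0$. Let
$\Omega\subset X$ be a finite union of small closed balls $B_i$ with
$\mu$-null boundaries, over each of which $\pi$ has a continuous
section. Using at each point the first ball which contains it, we get
a section $x\mapsto\hat x$ over $\Omega$ with values in a compact set
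$C$. For $x\in\Omega\cap T^{-n}\Omega$, define
$\gamma_n(x)\in\Gamma\cap Cg^nC^{-1}$ by
\[
\hat xg^n=\gamma_n(x)\,\widehat{T^nx}.
\]
These elements multiply along successive returns to $\Omega$. By
(\ref{eqtube}), applied with a slightly smaller $s$, there is $J\ge2$
such that $\gamma_j$ takes at most $e^{(j-1)s}$ values for each
$j\ge J$.

Let $\cA$ be the finite partition of $\widetilde X$ whose elements are
the following: the complement of $\Omega$; the set of points of
$\Omega$ which do not return before time $J$; and, for each $j<J$ and
each $\gamma$, the set of points of $\Omega$ with first return time
$j$ and $\gamma_j=\gamma$. We claim that every invariant probability
$\vartheta$ on $X$ satisfies
\begin{equation}\label{eqtail}
h_\vartheta(T)\le h_\vartheta(T,\cA)+s\,\vartheta(X\setminus\Omega).
\end{equation}
We may assume that $\vartheta$ is ergodic and, by Proposition
\ref{propupper}, that $\vartheta(\Omega)>0$. Let $\varepsilon>0$ and
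$\cA^n=\bigvee_{i=0}^nT^{-i}\cA$. By the ergodic theorem and the
Shannon--McMillan--Breiman theorem, for infinitely many $n$ there is a
set $Y_n\subset\Omega\cap T^{-n}\Omega$ of measure at least
$\vartheta(\Omega)^2/4$ with two properties. It meets at most
$e^{n(h_\vartheta(T,\cA)+\varepsilon)}$ elements of $\cA^n$, and each
of its points spends at most
$n(\vartheta(X\setminus\Omega)+\varepsilon)$ of the times $0,\dots,n$
outside $\Omega$.

An element of $\cA^n$ determines the times of the visits to $\Omega$,
and the element of $\Gamma$ attached to each return of length less
than $J$. A return of length $j\ge J$ contains $j-1$ times outside
$\Omega$ and allows at most $e^{(j-1)s}$ elements. Hence
\[
\frac1n\log\#\gamma_n(Y_n)\le h_\vartheta(T,\cA)+\varepsilon+
s\,(\vartheta(X\setminus\Omega)+\varepsilon),
\]
and Lemma \ref{lemcount} gives (\ref{eqtail}).

On $\widetilde X$, the measures $\mu_k$ converge weakly to the
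invariant probability $\widetilde\mu=c\mu+(1-c)\delta_\infty$. The
boundaries of the elements of $\cA$ lie in finitely many of the sets
$T^{-j}(\partial B_i)$, so they are $\widetilde\mu$-null. Therefore
\[
\limsup_{k\to\infty}h_{\mu_k}(T,\cA)\le h_{\widetilde\mu}(T,\cA)
\le c\,h_\mu(T).
\]
By (\ref{eqtail}), we get
$\limsup h_{\mu_k}(T)\le c\,h_\mu(T)+s(1-c\mu(\Omega))$. We now let
$\mu(\Omega)\to1$ and $s\downarrow\psi_\Gamma(\lambda(g))$.
\end{proof}

\section{The variational principle}

To reverse the inequality of Proposition \ref{propupper}, we construct
bounded orbits from products of elements of $\Gamma(v,n,\varepsilon)$.
In higher rank, the Cartan projections of such products drift away
from the line $\mathbb Rv$, and the corresponding orbits may diverge.
We cancel the drift after each factor by inserting powers of a few
fixed loxodromic elements.

We first need a way of concatenating elements of $\Gamma$. The use of
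a finite set of connecting elements goes back to Abels, Margulis and
Soifer \cite{ams}, and estimates like (1) below to
\cite{benoist1,quint1}.

\begin{lemma}\label{lemconcat}
Let $E\subset G$ be compact. There are a finite set $F\subset\Gamma$,
a map $f:E\times E\to F$, a compact set $C\subset G$ and $R>0$ with
the following property. Let $\gamma_i=k_ie^{w_i}l_i$, $i\ge1$, where
$k_i,l_i\in E$ and $w_i\in\fa$ satisfies $\alpha(w_i)\ge R$ for every
positive root $\alpha$. Put
\[
p_0=1,\qquad p_1=\gamma_1,\qquad
p_{i+1}=p_i\,f(l_i,k_{i+1})\,\gamma_{i+1}.
\]
Then
\begin{itemize}
\item[(1)] $\|\kappa(p_i)-\kappa(p_{i-1})-w_i\|\le R$ for all $i\ge1$;
\item[(2)] there is $x\in G$ with $xe^{\kappa(p_i)}\in p_iC$ for all
$i\ge0$.
\end{itemize}
\end{lemma}
\begin{proof}
The Bruhat cell $\oN P$ is Zariski open, and multiplication identifies
it with $\oN\times MA\times N$. For each $(l,k)\in E\times E$, the set
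$l^{-1}\oN Pk^{-1}$ meets $\Gamma$. By compactness, there are a finite
set $F$, a map $f$ and a compact set $Q\subset\oN P$ such that
$l\,f(l,k)\,k\in Q$ for all $l,k\in E$.

Choose compact neighborhoods $\oB\subset\oN$ and $B\subset N$ of the
identity with $Q\oB\subset\oN P$. Then $Q\oB\subset\oN_0Z_0N_0$ for
some compact sets $\oN_0\subset\oN$, $Z_0\subset MA$ and
$N_0\subset N$. Take $R$ so large that, if $\alpha(w)\ge R$ for all
positive roots and $b\in e^wZ_0$, then
\[
e^w\oN_0e^{-w}\subset\oB,\qquad b^{-1}BN_0b\subset B,\qquad
b\in M\exp(\fa^+).
\]
Let $q_i=l_if(l_i,k_{i+1})k_{i+1}\in Q$. Sending $u$ to the
$\oN$-component of $e^{w_i}q_iu$ defines a continuous map
$\oB\to\oB$. The inverse limit of this sequence of maps is nonempty by
compactness. Thus there are $u_0,u_1,\ldots\in\oB$ such that
\[
e^{w_i}q_iu_i\in u_{i-1}b_iN_0,\qquad\mbox{with } b_i\in e^{w_i}Z_0.
\]
By induction,
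\[
e^{w_1}q_1\cdots e^{w_i}q_iu_i\in u_0\,b_1\cdots b_i\,BN_0.
\]
The left side equals $k_1^{-1}p_il_i^{-1}q_iu_i$. Put $x=k_1u_0$ and
write $b_1\cdots b_i\in Me^{W_i}$, with $W_i\in\fa^+$ and $W_0=0$. We
obtain $xe^{W_i}\in p_iC_0$ for all $i\ge0$, where the compact set
$C_0$ depends only on $E$. By (\ref{eqkappa}), the vectors
$\kappa(p_i)-W_i$ are bounded in terms of $E$. So are the vectors
$W_i-W_{i-1}-w_i$, since $Z_0$ is compact. Enlarging $R$ and $C_0$
gives (1) and (2).
\end{proof}

\begin{proposition}\label{proplower}
Let $v=\lambda(g)\in\inte\cL$. Then $X$ contains compact
$T_g$-invariant sets whose entropies are arbitrarily close to
$\psi_\Gamma(v)$.
\end{proposition}
\begin{proof}
We may assume that $g=me^v$, and we write $T=T_g$ and $r=\dim\fa$. The
vector $v$ has positive coordinates in some basis of $\fa$ contained
in $\inte\cL$. Perturbing this basis and using (B1), we find
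loxodromic elements
\[
\delta_j=y_je^{\lambda_j}m_jy_j^{-1}\in\Gamma,\qquad
y_j\in G,\quad m_j\in M,\quad 1\le j\le r,
\]
whose Jordan projections $\lambda_j$ form a basis of $\fa$, with dual
basis $\ell_j$ satisfying $\ell_j(v)>0$. Choose $L$ such that
$L\ell_j(v)\ge2\|\ell_j\|+1$ for all $j$. Apply Lemma \ref{lemconcat}
to the union $E$ of $K$, the points $y_j$ and the sets $My_j^{-1}$,
and put
\[
R_1=(r+1)R+\sum_j\|\lambda_j\|,\qquad
C_1=C\,\{e^w:w\in\fa,\ \|w\|\le R_1\}\,M.
\]

Fix $0<s<\psi_\Gamma(v)$, and fix $\varepsilon>0$ so small that the
closed $\varepsilon$-ball around $v$ lies in $\inte\fa^+$. There are
arbitrarily large $n$ for which $S=\Gamma(v,n,\varepsilon)$ has at
least $e^{ns}$ elements. Take such an $n$ and put
$\tau=n+\lceil L\varepsilon n\rceil$. If $n$ is large, then
$R_1\le\varepsilon n$ and
\begin{equation}\label{eqsteer}
\varepsilon n\le\ell_j((\tau-n)v+z)\le n^2
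\qquad\mbox{whenever }\|z\|\le2\varepsilon n.
\end{equation}
Also, for large $n$, the elements of $S$, with fixed Cartan
decompositions, are allowed as factors in Lemma \ref{lemconcat}. So
are the powers $\delta_j^t=y_je^{t\lambda_j}(m_j^ty_j^{-1})$ with
integer $t\ge\varepsilon n-1$.

To each sequence $\omega=(\omega_1,\omega_2,\dots)$ in $S$ we
associate a sequence of factors, arranged in blocks of length $r+1$.
Writing $\beta_k=p_{k(r+1)}$ for the product of the first $k$ blocks,
we will have
\begin{equation}\label{eqbeta}
\|\kappa(\beta_k)-k\tau v\|\le R_1.
\end{equation}
This holds for $k=0$. Suppose that it holds for $k$, and write
\[
(k+1)\tau v-\kappa(\beta_k)-\kappa(\omega_{k+1})=\sum_jt_j\lambda_j.
\]
The left side is within $R_1+\varepsilon n$ of $(\tau-n)v$, so
$\varepsilon n\le t_j\le n^2$ by (\ref{eqsteer}). We take as the next
block
\[
\omega_{k+1},\ \delta_1^{\lfloor t_1\rfloor},\ \dots,\
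\delta_r^{\lfloor t_r\rfloor}.
\]
Part (1) of Lemma \ref{lemconcat}, which applies to finite sequences
since they can be prolonged, gives (\ref{eqbeta}) for $k+1$. Part (2),
applied to the resulting infinite sequence, gives $x(\omega)\in G$
such that
\begin{equation}\label{eqorbit}
x(\omega)g^{k\tau}\in\beta_k(\omega)C_1\qquad\mbox{for all }k\ge0.
\end{equation}
Let $Z$ be the closure of the union of the forward orbits of all the
points $\pi(x(\omega))$. It is forward invariant, and it is compact
because it lies in $\bigcup_{0\le i<\tau}T^i\pi(C_1)$.

It remains to estimate the entropy on $Z$. Right translation by $g$ is
Lipschitz on $G$, and $\pi$ is isometric on balls of a fixed radius
centered in $\pi^{-1}(Z)$. So there is $\eta\in(0,1)$ with the
following property, which is checked by induction on $i$: if
$x,x'\in\pi^{-1}(Z)$, $d(x,x')\le\eta$ and
$d(T^i\pi x,T^i\pi x')\le\eta$ for $0\le i\le k\tau$, then
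$d(xg^i,x'g^i)\le\eta$ for the same values of $i$. If this happens for
$x(\omega)$ and $x(\omega')$, then (\ref{eqorbit}) gives
\[
\beta_j(\omega)^{-1}\beta_j(\omega')\in\Gamma\cap C_1UC_1^{-1}
\qquad(1\le j\le k),
\]
where $U$ is the unit ball of $G$. The cardinality $D$ of the set on
the right does not depend on $n$. Moreover, the pair
$(\beta_{j-1},\beta_j)$ determines $\omega_j$ up to
\[
D_n=(\#F+1)^{r+1}n^{2r}
\]
possibilities, since $\omega_j$ is known once the connecting elements
and the exponents of the block are known.

Cover $C_1$ by $c$ sets of diameter at most $\eta$, and let
$G_{k\tau}$ be the least cardinality of a $(k\tau,\eta/2)$-spanning
set of $Z$. Counting the words $(\omega_1,\dots,\omega_k)$, we get
$(\#S)^k\le c\,G_{k\tau}(DD_n)^k$ for all $k$. Hence
\[
h(T|_Z)\ge\frac{ns-\log(DD_n)}{\tau}.
\]
The right side tends to $s/(1+L\varepsilon)$ as $n\to\infty$, and $L$
does not depend on $s$ or $\varepsilon$. Finally, the compact
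invariant set $\bigcap_{i\ge0}T^iZ$ carries the same invariant
probabilities as $Z$. So it has the same entropy, which is at most
$\psi_\Gamma(v)$ by Proposition \ref{propupper}.
\end{proof}

Putting the two bounds together, we obtain the first main result.

\begin{theorem}\label{thmvp}
Let $\Gamma$ be a Zariski dense discrete subgroup of $G$ and let
$g\in G$. If $\lambda(g)\in\inte\cL$, then
\[
h(T_g)=\sup_\mu h_\mu(T_g)=\sup_Zh(T_g|_Z)=\psi_\Gamma(\lambda(g)),
\]
where $Z$ ranges over the compact invariant subsets of $X$. If
$\lambda(g)\in\partial\cL$, then $h(T_g)\le\psi_\Gamma(\lambda(g))$.
If $\lambda(g)\notin\cL$, then $h(T_g)=0$.
\end{theorem}
\begin{proof}
The upper bounds follow from (\ref{eqpatrao}) and Proposition
\ref{propupper}. The variational principle on a compact invariant set
$Z$ gives $h(T_g|_Z)\le\sup_\mu h_\mu(T_g)$, so the lower bound
follows from Proposition \ref{proplower}.
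\end{proof}

\section{Measures of maximal entropy}

We begin by recalling the BMS measures. Define
$\sigma,\osigma:G\to\fa$ by $x\in Ke^{\sigma(x)}N$ and
$x\in Ke^{\osigma(x)}\oN$. For $\xi=xP$ and $\eta=x\oP$, the
quantities
\[
\sigma(\gamma,\xi)=\sigma(\gamma x)-\sigma(x),\quad
\osigma(\gamma,\eta)=\osigma(\gamma x)-\osigma(x),\quad
\langle\xi,\eta\rangle=\sigma(x)-\osigma(x)
\]
do not depend on the choice of $x$. The pairs $(xP,x\oP)$ are called
\emph{transverse}. They form a Zariski open subset $\mathcal T$ of
$G/P\times G/\oP$, and the coordinates
$(\xi,\eta,s)=(xP,x\oP,\sigma(x))$ identify $G/M$ with
$\mathcal T\times\fa$.

Given $\varphi\in\fa^*$, a \emph{$\varphi$-conformal pair} consists of
probabilities $\nu$ on $G/P$ and $\onu$ on $G/\oP$ such that
\[
\nu(\gamma Y)=\int_Ye^{-\varphi(\sigma(\gamma,\xi))}d\nu(\xi),\qquad
\onu(\gamma Y)=\int_Ye^{\varphi(\osigma(\gamma,\eta))}d\onu(\eta)
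\]
for all $\gamma\in\Gamma$ and all Borel sets $Y$. In the usual
terminology, these are conformal measures for $\varphi$ and
$\varphi\circ\iota$, where $\iota$ is the opposition involution. The
Radon measure
\[
e^{\varphi(\langle\xi,\eta\rangle)}d\nu(\xi)\,d\onu(\eta)\,ds
\]
on $G/M$ is $\Gamma$-invariant. It defines an $MA$-invariant measure
$\bms$ on $X$, the \emph{BMS measure} of the pair. We use two further
results, in the first of which we take into account that
$\psi_\Gamma\circ\iota=\psi_\Gamma$.
\begin{itemize}
\item[(Q2)] If a $\varphi$-conformal pair exists, then
$\varphi\ge\psi_\Gamma$. Conversely, such a pair exists if
$\varphi\ge\psi_\Gamma$ with equality at some point of $\inte\fa^+$
\cite[Theorems 8.1 and 8.4]{quint2}.
\item[(FL)] If $\bms$ is finite and $v\in\inte\fa^+$, then the entropy
of $T_{e^v}$ with respect to $\bms/\bms(X)$ is $\varphi(v)$
\cite[Section 3]{fl}.
\end{itemize}

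Fix a $\varphi$-conformal pair. The supports of $\nu$ and $\onu$ are
$\Gamma$-invariant, hence Zariski dense, so every nonempty Zariski
open set has positive measure. For $x\in G$, the map $u\mapsto xuP$
identifies $\oN$ with such a set. Thus
\[
d\nu_x(u)=e^{\varphi(\sigma(xu))}d\nu(xuP),\qquad
d\onu_x(n)=e^{-\varphi(\osigma(xn))}d\onu(xn\oP)
\]
define nonzero Radon measures on $\oN$ and on $N$. They depend only on
$\pi(x)$, and
\begin{equation}\label{eqleaf}
\nu_{xu}(Y)=\nu_x(uY),\qquad
\nu_{xz}(z^{-1}Yz)=e^{\varphi(w)}\nu_x(Y)
\end{equation}
for $u\in\oN$ and $z\in Me^w$.

We say that a probability $\mu$ on $X$ is \emph{$\oN$-conformal} if
the measure $d\mu(x)\,d\nu_x(u)$ on $X\times\oN$ is invariant under
the involution $(x,u)\mapsto(xu,u^{-1})$. We define
\emph{$N$-conformal} probabilities in the same way, using $\onu_x$.
Both properties are preserved by taking averages of measures. By
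(\ref{eqleaf}) and its analogue for $\onu_x$, they are also preserved
by right translations by $MA$.

The next lemma adapts the convexity argument of Ledrappier and Young
\cite{ly}, which was used for the Haar measure in \cite{mt} and in
rank one in \cite{op}. It rests on the following fact, valid for every
discrete subgroup (see \cite[Proposition 9.2]{mt} and
\cite[Section 7]{el}). Let $a=e^v$, with $v\in\inte\fa^+$, and let
$\mu$ be an ergodic $T_a$-invariant probability. Then there is a
measurable partition $\cP$ of $X$ such that
\begin{itemize}
\item[(i)] for almost every $x$, the map $u\mapsto xu$ is injective on
$\oN$ and the atom $\cP(x)$ equals $xV_x$, where $V_x$ is a bounded
neighborhood of $1$ in $\oN$;
\item[(ii)] $(T_a^{-1}\cP)(x)\subset\cP(x)$ for almost every $x$;
\item[(iii)] $h_\mu(T_a)=H_\mu(T_a^{-1}\cP\mid\cP)$.
\end{itemize}

\begin{lemma}\label{lemjensen}
Let $a=e^v$, with $v\in\inte\fa^+$. Every ergodic $T_a$-invariant
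probability $\mu$ with $h_\mu(T_a)=\varphi(v)$ is $\oN$-conformal and
$N$-conformal.
\end{lemma}
\begin{proof}
Write $T=T_a$. We first check that $1\in\operatorname{supp}\nu_x$
almost everywhere. If $x\in G$ projects to a recurrent point, then
$xa^{n_k}=\gamma_ky_k$, with $n_k\to\infty$, $\gamma_k\in\Gamma$ and
$y_k\to x$. Take $\xi\in\operatorname{supp}\nu$ in the open set
$x\oN P/P$. Then $\gamma_k\xi=xa^{n_k}y_k^{-1}\xi\to xP$, so
$xP\in\operatorname{supp}\nu$, as required.

It follows that $f(x)=\nu_x(V_x)$ is positive and finite almost
everywhere. Let $\nu^\cP_x$ be the image of $f(x)^{-1}\nu_x|_{V_x}$
under $u\mapsto xu$. By (\ref{eqleaf}), this probability depends only
on the atom $\cP(x)$. Let $\mu^\cP_x$ be the conditional measure of
$\mu$ on the same atom. Put $\cP_n=T^{-n}\cP$ and
\[
p_n(x)=\nu_x^\cP(\cP_n(x)),\qquad q_n(x)=\mu_x^\cP(\cP_n(x)).
\]
Since $\cP_n(x)=xa^nV_{T^nx}a^{-n}$, equation (\ref{eqleaf}) gives
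\[
p_n(x)=e^{-n\varphi(v)}f(T^nx)/f(x).
\]
As $p_n\le1$, the function $\log f\circ T^n-\log f$ is bounded above.
It is therefore integrable with integral zero, as one sees by
truncating $\log f$ and applying monotone convergence to the positive
and negative parts. Using (ii), (iii) and the hypothesis, we get
\[
-\int\log p_n\,d\mu=n\varphi(v)=H_\mu(\cP_n\mid\cP)
=-\int\log q_n\,d\mu.
\]
In particular, $q_n>0$ almost everywhere. The integral of $p_n/q_n$
against $\mu^\cP_x$ is then a sum of $\nu_x^\cP$-measures of disjoint
atoms, so $\int p_n/q_n\,d\mu\le1$. Since
$\int\log(p_n/q_n)\,d\mu=0$ and $\log t<t-1$ for $t\ne1$, we conclude
that $p_n=q_n$ almost everywhere.

By recurrence, the diameter of $\cP_n(y)$ decreases to zero for almost
every $y$. Hence, for almost every $x$ and every bounded continuous
function $\phi$,
\[
\left|\int\phi\,d\mu^\cP_x-\int\phi\,d\nu_x^\cP\right|\le
\int\operatorname{osc}(\phi,\cP_n(y))\,d\mu_x^\cP(y)\longrightarrow0,
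\]
where $\operatorname{osc}$ denotes oscillation. This shows that
$\mu_x^\cP=\nu_x^\cP$.

The atoms of $T^n\cP$ are the sets $xV^n_x$, where
$V_x^n=a^{-n}V_{T^{-n}x}a^n$. By invariance and (\ref{eqleaf}), the
conditional measures of $\mu$ on them are also normalized restrictions
of $\nu_x$. Consider the restriction of $d\mu(x)\,d\nu_x(u)$ to
$\{u\in V_x^n\}$. Under $(x,u)\mapsto(x,xu)$, it becomes the law of
two conditionally independent points of the same atom, multiplied by
the function $\nu_x(V^n_x)$, which is constant on atoms. So this
restriction is invariant under the involution. By recurrence, $V_x^n$
increases to $\oN$ almost everywhere, and thus $\mu$ is
$\oN$-conformal.

Replacing $(\fa^+,v,\varphi)$ by $(-\fa^+,-v,-\varphi)$ interchanges
$N$ with $\oN$ and $\nu$ with $\onu$. Since
$h_\mu(T^{-1})=h_\mu(T)$, the same proof shows that $\mu$ is
$N$-conformal.
\end{proof}

The two properties just obtained say nothing directly about the
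directions of $A$. We now show that together they determine the
measure. As in the Hopf argument of \cite{bllo}, the missing
invariance comes from (B2).

\begin{lemma}\label{lemrigid}
Let $\mu$ be an $M$-invariant probability on $X$ which is
$\oN$-conformal and $N$-conformal. Then $\bms$ is finite and
$\mu=\bms/\bms(X)$.
\end{lemma}
\begin{proof}
We lift the measures to $\Gamma$-invariant Radon measures on $G$,
keeping the notation. The lifts have the same symmetries. In
particular, for every Borel set $Y\subset G$,
\[
\int_Y\nu_x(\oN)\,d\mu(x)=\int\nu_x\{u:xu\in Y\}\,d\mu(x).
\]
Since $\nu_x(\oN)>0$, the set $Y$ is $\mu$-null whenever the right
side vanishes. The analogous statement for $N$ shows that
$\mu\{x:x\oP\in W\}=0$ if $\onu(W)=0$. Now let $Y_0\subset\mathcal T$
be $(\nu\times\onu)$-null. By Fubini's theorem, the slice
$\{\xi:(\xi,x\oP)\in Y_0\}$ is $\nu$-null for $\mu$-almost every $x$.
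The displayed identity then gives
\begin{equation}\label{eqac}
\mu\{x:(xP,x\oP)\in Y_0\}=0.
\end{equation}

Let $\mu'$ be the average of the right translates of $\mu$ by $e^w$,
for $w$ in a ball of $\fa$ centered at the origin. It satisfies the
same hypotheses as $\mu$. By (\ref{eqac}) and Fubini's theorem, it is
absolutely continuous with respect to $\bms$ on $G/M$. Let
$\Phi(\xi,\eta,s)$ be its density. This is a $\Gamma$-invariant
function, locally integrable in $s$ for almost every $(\xi,\eta)$.

Right multiplication by $N$ preserves the coordinates $\xi$ and $s$.
Writing $\eta'=xn\oP$, the measure $d\mu'(x)\,d\onu_x(n)$ projects to
\[
\Phi(\xi,\eta,s)\,
e^{\varphi(\langle\xi,\eta\rangle+\langle\xi,\eta'\rangle-s)}\,
d\nu(\xi)\,ds\,d\onu(\eta)\,d\onu(\eta'),
\]
on the set where $\eta$ and $\eta'$ are transverse to $\xi$. The
involution interchanges $\eta$ and $\eta'$, so $\Phi$ is essentially
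independent of $\eta$. The same argument applies to $\oN$, which
preserves $\eta$ and $s-\langle\xi,\eta\rangle$. Thus there are
measurable functions $\Phi_\pm$ such that, almost everywhere,
\[
\Phi(\xi,\eta,s)=\Phi_+(\xi,s)=\Phi_-(\eta,s-\langle\xi,\eta\rangle).
\]

Let $\Lambda=\operatorname{supp}\nu$ and let $\Lambda_\eta$ be the
open subset of the points of $\Lambda$ which are transverse to $\eta$.
For $\eta$ in a set $W$ of full $\onu$-measure, the identity
\[
\Phi_+(\xi,\cdot)=\Phi_-(\eta,\cdot-\langle\xi,\eta\rangle)
\]
holds in $L^1_{\rm loc}(\fa)$ for $\nu$-almost every
$\xi\in\Lambda_\eta$. Its right side is a continuous map from
$\Lambda_\eta$ to $L^1_{\rm loc}(\fa)$. Two of these maps agree almost
everywhere, hence everywhere, on their common domain. Furthermore, any
two points of $\Lambda$ lie in a common $\Lambda_\eta$ with
$\eta\in W$, since nonempty Zariski open sets have positive
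$\onu$-measure. Therefore $\xi\mapsto\Phi_+(\xi,\cdot)$ has a
continuous version on $\Lambda$, all of whose values are translates of
one another. They have a common closed group of periods
$H\subset\fa$.

By continuity, the invariance relation
\[
\Phi_+(\gamma\xi,\cdot+\sigma(\gamma,\xi))=\Phi_+(\xi,\cdot)
\]
holds for every $\xi\in\Lambda$ and $\gamma\in\Gamma$. Let
$\gamma=yme^{\lambda(\gamma)}y^{-1}$ be loxodromic. Its fixed point
$\xi=yP$ attracts the open set $y\oN P/P$, which meets $\Lambda$, so
$\xi\in\Lambda$. Since $\sigma(\gamma,\xi)=\lambda(\gamma)$, we get
$\lambda(\gamma)\in H$. By (B2), $H=\fa$, and so $\Phi$ is constant.

Returning to $X$, we conclude that $\bms$ is finite and that
$\mu'=\bms/\bms(X)$. As the radius of the ball tends to zero, $\mu'$
converges weakly to $\mu$, which proves the lemma.
\end{proof}

We can now prove the second main result.

\begin{theorem}\label{thmmme}
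Let $\Gamma$ be a Zariski dense discrete subgroup of $G$ and let
$g\in G$ satisfy $v=\lambda(g)\in\inte\cL$. The following are
equivalent.
\begin{itemize}
\item[(1)] There is a $T_g$-invariant probability $\mu$ with
$h_\mu(T_g)=h(T_g)$.
\item[(2)] There are $T_g$-invariant probabilities $\mu_k$, not
converging vaguely to zero, with $h_{\mu_k}(T_g)\to h(T_g)$.
\item[(3)] The space $X$ carries a finite BMS measure $\bms$.
\end{itemize}
In this case, if $g$ is conjugated into $Me^v$, the measures of
maximal entropy are exactly the invariant probabilities which have the
same projection to $X/M$ as $\bms/\bms(X)$.
\end{theorem}
\begin{proof}
By Theorem \ref{thmvp}, $h(T_g)=\psi_\Gamma(v)$. It is clear that (1)
implies (2). If (2) holds, a subsequence converges vaguely to $c\mu$,
where $c>0$ and $\mu$ is an invariant probability. Proposition
\ref{propescape} gives $h_\mu(T_g)\ge\psi_\Gamma(v)$, which is (1).

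Assume now that $g=ma$, with $m\in M$ and $a=e^v$. The maps $T_g$ and
$T_a$ induce the same homeomorphism of $X/M$. Their iterates are
equicontinuous along each fiber, since
$d(xm_1g^n,xm_2g^n)\le d(m_1,m_2)$ for $m_1,m_2\in M$, and likewise
for $a$. A factor map of compact systems whose fibers have zero
topological entropy preserves the entropy of every invariant
probability \cite{lw}. Applying this to the one point
compactifications, we see that the projection to $X/M$ preserves
entropy for both maps. Hence, if $\mu$ is $T_g$-invariant, its
$M$-average $\widehat\mu$ is $T_a$-invariant and
\begin{equation}\label{eqM}
h_{\widehat\mu}(T_a)=h_\mu(T_g).
\end{equation}

Suppose that $\mu$ is as in (1). Since $\psi_\Gamma$ is concave,
homogeneous and finite near $v$, there is $\varphi\in\fa^*$ with
$\varphi\ge\psi_\Gamma$ and $\varphi(v)=\psi_\Gamma(v)$. Take any
$\varphi$-conformal pair, which exists by (Q2). By (\ref{eqM}) and
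Proposition \ref{propupper}, almost every ergodic component of
$\widehat\mu$ has entropy $\varphi(v)$. By Lemma \ref{lemjensen},
these components are $\oN$-conformal and $N$-conformal, and then so is
$\widehat\mu$. Lemma \ref{lemrigid} shows that the BMS measure of the
pair is finite and proportional to $\widehat\mu$. This gives (3).

Conversely, let $\bms$ be a finite BMS measure, coming from a
$\varphi$-conformal pair. By (FL) and (Q2), the entropy of $T_a$ with
respect to $\bms/\bms(X)$ is $\varphi(v)\ge\psi_\Gamma(v)$, and
equality holds by Proposition \ref{propupper}. By (\ref{eqM}), every
$T_g$-invariant probability with $M$-average $\bms/\bms(X)$ has
maximal entropy. The measure $\bms/\bms(X)$ is itself one of them,
which gives (1). Finally, the previous paragraph applies to this pair
and shows that there are no other measures of maximal entropy.
\end{proof}

\section{Topological entropy and lattices}

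Fr\k{a}czyk and Lee proved in \cite[Theorem 1.6]{fl} that, if $X$
carries a finite BMS measure, then $G=G_0G_1\cdots G_q$ and $\Gamma$
is commensurable with $\Gamma_0\Gamma_1\cdots\Gamma_q$. Here
$\Gamma_0$ is a lattice in $G_0$ and, for $i\ge1$, $\Gamma_i$ is a
discrete subgroup of a simple factor $G_i$ of rank one. Their
hypothesis is the existence of a finite measure which is invariant
under all of $A$ and has a local product structure. By Theorem
\ref{thmmme}, the same conclusion follows as soon as a single
translation $T_g$, with $\lambda(g)\in\inte\cL$, has a measure of
maximal entropy. In the absence of factors of rank one, this takes the
following form.

\begin{theorem}\label{thmlattice}
Suppose that $G$ has no simple factor of real rank one, and let
$\lambda(g)\in\inte\cL$. Then $T_g$ has a measure of maximal entropy
if and only if $\Gamma$ is a lattice. If $\Gamma$ is not a lattice,
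then, for every compact $\Omega\subset X$ and every $c>0$,
\[
\sup\{h_\mu(T_g):\mu(\Omega)\ge c\}<h(T_g).
\]
If moreover $G$ is simple, Bowen's formula $h(T_g)=2\rho(\lambda(g))$
holds if and only if $\Gamma$ is a lattice.
\end{theorem}
\begin{proof}
The Haar measure is the BMS measure of the $2\rho$-conformal pair
formed by the $K$-invariant probabilities. By the result of \cite{fl}
quoted above, condition (3) of Theorem \ref{thmmme} therefore holds
exactly for lattices. This gives the first assertion. If the displayed
inequality failed, condition (2) of that theorem would hold, which
gives the second.

For $G$ simple of rank at least two, Quint proved in \cite{quint3}
that $\psi_\Gamma<2\rho$ on $\fa^+\setminus\{0\}$ unless $\Gamma$ is a
lattice, in which case $\psi_\Gamma=2\rho$ on $\fa^+$. The last
assertion now follows from Theorem \ref{thmvp}.
\end{proof}

One half of Bowen's value is also a threshold, this time for arbitrary
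$G$.

\begin{proposition}
The representation $L^2(X)$ is tempered if and only if
$h(T_g)\le\rho(\lambda(g))$ for every $g\in G$.
\end{proposition}
\begin{proof}
Lutsko, Weich and Wolf proved in \cite{lww} that $L^2(X)$ is tempered
if and only if $\psi_\Gamma\le\rho$. By Theorem \ref{thmvp}, this
inequality implies the stated bound, and the stated bound implies that
$\psi_\Gamma\le\rho$ on $\inte\cL$. In the latter case, take $v\in\cL$
and $w\in\inte\cL$. By (Q1), for all $t>0$,
\[
\psi_\Gamma(v)\le\psi_\Gamma(v+tw)\le\rho(v+tw),
\]
and we let $t\downarrow0$.
\end{proof}

We close with an example showing that the formula of Theorem
\ref{thmvp} can fail on $\partial\cL$, even for loxodromic $g$. Let
$G=\mathrm{PSL}_2(\mathbb R)\times\mathrm{PSL}_2(\mathbb R)$. Fix a
point $o$ of the hyperbolic plane $\mathbb H$, so that the two
coordinates of $\kappa(g_1,g_2)$ are the distances from $o$ to $g_1o$
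and to $g_2o$. Consider the surfaces
\[
S_2=\mathbb C\setminus\mathbb Z,\qquad S_1=S_2\setminus\{i\},
\]
with their complete hyperbolic metrics. Write
$S_j=\Gamma_j\backslash\mathbb H$, with $o$ lying over a common base
point. The inclusion lifts to a holomorphic map
$F:\mathbb H\to\mathbb H$ fixing $o$, which is equivariant for a
surjective and noninjective homomorphism $\chi:\Gamma_1\to\Gamma_2$.
The graph $\Gamma$ of $\chi$ is discrete, and it is Zariski dense by
Goursat's lemma. Let $v=(1,1)$ and $g=e^v$. We claim that
\[
h(T_g)=0<\psi_\Gamma(v).
\]

If $T_g$ had an invariant probability, some orbit would return
infinitely often to a compact set. This would give unit speed geodesic
rays $c_1,c_2$ in $\mathbb H$ such that, at each return time $n$, the
points $c_1(n)$ and $c_2(n)$ are at bounded distance from $\gamma o$
and $\chi(\gamma)o=F(\gamma o)$ respectively, for some
$\gamma\in\Gamma_1$. Since $F$ does not increase distances,
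$F(c_1(n))$ would be at bounded distance from $c_2(n)$. The curve
$F(c_1([0,n]))$ would then have length at least $n-O(1)$. But, by the
Schwarz lemma, $F$ contracts by a factor less than one over each
compact subset of $S_1$. So each return shortens this curve by a
definite amount, a contradiction. Thus $h(T_g)=0$.

On the other hand, let $\Delta\subset\Gamma_2$ be a convex cocompact
Schottky subgroup, with critical exponent $\delta>0$. The based
geodesic loops representing its elements lie in a compact set
$Y\subset S_2$. Integer translations are isometries of $S_2$, and
$S_1-k$ contains $S_2\cap\{|z|<k\}$. The hyperbolic metrics of the
latter domains converge locally uniformly to that of $S_2$. Hence,
given $\varepsilon>0$, there is $k$ such that the metric of $S_1$ is
at most $1+\varepsilon$ times that of $S_2$ on $Y+k$. Translate the
loops by $k$ and join them to the base point by a fixed path in $S_1$.
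Distinct loops give distinct elements of $\Gamma$, and a loop of
length $\ell$ gives an element whose Cartan projection has both
coordinates between $\ell-O(1)$ and $(1+\varepsilon)\ell+O(1)$. Since
$\varepsilon$ is arbitrary, $\psi_\Gamma(v)\ge\delta>0$.

\end{document}
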